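\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Next}{Next}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{note}[proposition]{Note}

\begin{document}

\title[The traveling salesman problem for Lipschitz surfaces]{THE TRAVELING SALESMAN PROBLEM FOR LIPSCHITZ SURFACES: EUCLIDEAN SPACE AND THE HEISENBERG GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

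\begin{abstract}
We show that an arbitrary bounded subset of $\R^n$ lies in a Lipschitz image of $[0,1]^d$ whenever a sum of squares of $\beta$ numbers is bounded. This extends the constructive half of Jones's traveling salesman theorem to every dimension $d$. In scale invariant form the condition is also necessary. We also characterize the subsets of Lipschitz images of $[0,1]^d$, $d\ge2$, in the Heisenberg group, and the metric spaces that are Lipschitz images of subsets of $[0,1]^d$. The main tools are a packing estimate based on monotone transport maps and a principle that turns big pieces of every measure into a single parametrization.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $n>d\ge2$ and put
\[
\alpha=1-\frac1d,\qquad q=\frac2\alpha=\frac{2d}{d-1}.
\]
Distances in every metric space are written $|x-y|$. For a metric space $E$, let $L(E)$ be the infimum of those $L>0$ for which $E$ is the image of a subset of $[0,L]^d$ under a $1$-Lipschitz map. When $E\subset\R^n$, Kirszbraun's theorem extends the map to the whole cube. For $d=1$ this quantity would be the length of the shortest curve through $E$.

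For a Radon measure $\mu$ on $\R^n$ and a half-open dyadic cube $Q$ of side $\ell(Q)$, set
\[
\beta_\mu(Q)=\inf_P\Big(\int_{3Q}\Big(\frac{\dist(x,P)}{\ell(Q)}\Big)^q d\mu(x)\Big)^{1/q},
\qquad J(\mu)=\sum_Q\beta_\mu(Q)^2\ell(Q),
\]
where $P$ ranges over affine $d$-planes. Let $J(E)$ be the supremum of $J(\mu)$ over the finitely supported probability measures on $E$. Our main result is the following.

\begin{maintheorem}\label{t:main}
There is $C=C(n)$ such that every $E\subset\R^n$ satisfies
\begin{equation}\label{e:main}
L(E)\le C\big(\diam E+J(E)\big).
\end{equation}
\end{maintheorem}

No regularity or flatness is assumed of $E$. For $d=1$ we would have $q=\infty$, and \eqref{e:main} would be Jones's construction of a curve. In terms of Jones's numbers $\beta_E(3Q)=\ell(Q)^{-1}\inf_P\sup_{E\cap3Q}\dist(\cdot,P)$, H\"older's inequality and \eqref{e:main} give the explicit bound
\[
L(E)\le C\diam E+C\sum_{k\in\mathbb Z}\Big(\sum_{\ell(Q)=2^{-k}}\big(\beta_E(3Q)^2\ell(Q)\big)^d\Big)^{1/d}.
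\]
The scale invariant form of Theorem \ref{t:main} is an equivalence.

\begin{maintheorem}\label{t:uniform}
For every $E\subset\R^n$ the following are equivalent.
\begin{enumerate}[(a)]
\item There is $C$ such that $L(E\cap B)\le Cr$ for every ball $B$ of radius $r$.
\item There is $C'$ such that $J(E\cap B)\le C'r$ for every ball $B$ of radius $r$.
\end{enumerate}
Each constant may be taken to depend only on the other and on $n$.
\end{maintheorem}

In a general metric space, $L$ is comparable to the cost of a $d$-dimensional tour. A list of $N^d$ points of $E$, with repetitions allowed, can be arranged as an array $(x_a)$ indexed by $a\in\{1,\dots,N\}^d$. Define
\[
A(E)=\sup_N\ \sup_{\text{lists}}\ \min_{\text{arrangements}}\ N^{1-d}\sum_{|a-b|=1}|x_a-x_b|.
\]

\begin{maintheorem}\label{t:metric}
There is $C=C(d)$ such that $C^{-1}A(E)\le L(E)\le CA(E)$ for every metric space $E$.
\end{maintheorem}

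Thus control of the \emph{average} step suffices for a Lipschitz parametrization. For curves this is what arclength provides.

Let $\H$ be the first Heisenberg group with its Carnot--Carath\'eodory distance. Lipschitz maps into $\H$ do not in general extend, so we let $L_\H(E)$ be the infimum of those $L$ for which $E\subset f([0,L]^d)$ with $f:[0,L]^d\to\H$ $1$-Lipschitz. For a metric space $E$ put
\[
M(E)=\sup_\mu\int_E\int_0^{\diam E}\frac{dr}{\mu(B(x,r))^{1/d}}\,d\mu(x),
\]
again over finitely supported probability measures on $E$.

\begin{maintheorem}\label{t:heis}
There is $C=C(d)$ such that $C^{-1}M(E)\le L_\H(E)\le CM(E)$ for every $E\subset\H$.
\end{maintheorem}

Finally, we obtain a pointwise criterion for the rectifiability of measures that may be singular to Hausdorff measure.

\begin{maintheorem}\label{t:measure}
Let $\mu$ be any Radon measure on $\R^n$. Up to a $\mu$-null set, countably many Lipschitz images of $[0,1]^d$ cover the set where
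\[
j_\mu(x)=\sum_{Q:\ x\in3Q,\ \ell(Q)\le1}\frac{\beta_\mu(Q)^2\ell(Q)}{\mu(3Q)}<\infty .
\]
\end{maintheorem}

\subsection{Background}
Jones \cite{Jo2} characterized the subsets of rectifiable curves in the plane. Okikiolu \cite{Ok} completed the theorem in $\R^n$, and Schul \cite{Sc} proved it in Hilbert space. In $\H$, Ferrari, Franchi and Pajot \cite{FFP} gave a sufficient condition, and Li and Schul \cite{LS1,LS2} found that the critical power of $\beta$ is $4$. Li \cite{Li} later treated all Carnot groups. The present paper starts from the question of \cite{LS1} and replaces the interval by a cube.

Much less was known for cubes. The theory of David and Semmes \cite{DS} concerns Ahlfors regular sets. The higher dimensional traveling salesman theorems of Azzam and Schul \cite{AS}, Villa \cite{Vi} and Hyde \cite{Hy} compare sums of $\beta^2\ell^d$ with the measure of a surface, and do not provide a Lipschitz parametrization. David and Toro \cite{DT} construct bi-Lipschitz parametrizations, assuming flatness at all scales and a uniformly bounded square function. Balka and Keleti \cite{BK} show that upper box dimension less than $d$ implies $L(E)<\infty$, and Badger and Schul \cite{BS2} give a summability condition that can reach dimension $d$. Both of these conditions force $\mathcal H^d(E)=0$.

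Theorem \ref{t:metric} gives an answer, for subsets of cubes, to \cite[Question 1.1(a)]{BK}. Theorem \ref{t:measure} is a counterpart of the sufficient condition of Badger and Schul \cite{BS1} for curves. It complements the criteria of \cite{AT,ENV}, which use $L^2$ numbers normalized by $\ell(Q)^d$. See \cite{Ba} for the current state of the problem for singular measures.

\begin{remark}
Inequality \eqref{e:main} can be reversed for sets that are bi-Lipschitz to a subset of a tree (Corollary \ref{c:tree}), but not for all sets. Proposition \ref{p:example} gives two sets with comparable densities and $\beta$ numbers at all locations and scales, only one of which lies on a Lipschitz surface. So for $d\ge2$ no condition on the size of these quantities is both necessary and sufficient. We do not know an explicit multiscale formula for $L(E)$ that is valid for all $E\subset\R^n$.
\end{remark}

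Several of our ingredients are borrowed. The stopping time argument is in the style of \cite{DS,Le,AT}. Lemma \ref{l:flat} runs the construction of \cite{DT} backwards, from fine scales to coarse ones. Lemma \ref{l:cover} follows Jones \cite{Jo1}. Adding a monotone map to the identity is Minty's device \cite{Mi}. The Brunn--Minkowski inequality was used to bound embeddings of ultrametrics in \cite{BCIS}; we understand that Alberti and Cs\"ornyei have also studied obstructions for Cantor sets in unpublished work. The quantity $M$ has the form of the majorizing measure functionals of Fernique and Talagrand.

\subsection{About constants}
We write $a\lesssim b$ for $a\le Cb$. Unless a subscript indicates otherwise, $C$ depends only on $d$, and on $n$ or a doubling constant when an ambient space is present. The order of the choice of constants matters most in Section \ref{s:construction}, and is recorded in Note \ref{n:constants}.

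Part A proves the five theorems from two packing estimates, Propositions \ref{p:spread} and \ref{p:pack}. These are proved in Part B, which uses only the definitions of Section \ref{s:expanding}.

\section*{PART A}

\section{Preliminaries}

\subsection{Expanding maps and packing}\label{s:expanding}
Balls are closed, $\cN_t(S)$ is the closed $t$-neighborhood of $S$, and $|S|$ is Lebesgue measure. We often use H\"older's inequality in the form
\begin{equation}\label{e:holder}
\sum r_im_i^\alpha\le\Big(\sum r_i^d\Big)^{1/d}\Big(\sum m_i\Big)^\alpha .
\end{equation}

A map $g$ is \emph{expanding} if $|g(x)-g(y)|\ge|x-y|$ for all $x,y$. Thus $L(E)$ is the least side of a cube in $\R^d$ into which $E$ has an expanding map. By Tychonoff's theorem, $L(E)$ is the supremum of $L(X)$ over finite $X\subset E$.

For a finite metric space $X$ and $\rho>0$, let $s(X,\rho)$ be the infimum of all $s>0$ with this property: for \emph{every} bounded measurable $S\subset\R^d$ with $|S|\ge s^d$, there is an expanding map $X\to\cN_\rho(S)$. This quantity is nonincreasing in $\rho$ and vanishes when $X$ is a point. Taking $S$ to be a cube gives
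\begin{equation}\label{e:Ls}
L(X)\le s(X,\rho)+2\rho .
\end{equation}

\begin{proposition}\label{p:spread}
Let $p_1,\dots,p_N$ be points, not necessarily distinct, in a ball of radius $r$ in $\R^d$, and let $r_i\ge0$. There are $z_i\in\R^d$ with $|z_i|\lesssim r+(\sum_jr_j^d)^{1/d}$ and
\[
|z_i-z_j|\ge|p_i-p_j|+r_i+r_j\qquad(i\ne j).
\]
\end{proposition}

\begin{proposition}\label{p:pack}
Let a finite metric space $X$ be partitioned into $X_1,\dots,X_N$. Let $0<r_i\le r$, $s_i=s(X_i,r_i)$ and $\Lambda\ge1$.
\begin{enumerate}[(a)]
\item If $\diam X\le\Lambda r$, then $s(X,r)\le(\sum s_i^d)^{1/d}+C_\Lambda N^{1/d}r$.
\item Suppose there are $p_i\in B(0,\Lambda r)\subset\R^d$ with $|x-y|\le|p_i-p_j|+\Lambda(r_i+r_j)$ for all $i,j$ and all $x\in X_i$, $y\in X_j$. Then
\[
s(X,r)\le\Big(\sum(s_i+C_\Lambda r_i)^d\Big)^{1/d}+C_\Lambda r .
\]
\end{enumerate}
\end{proposition}

No constant multiplies the $s_i$. This allows us to iterate the proposition over any number of scales.

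\subsection{From big pieces to a single piece}

\begin{lemma}\label{l:big}
There is $\epsilon_0=\epsilon_0(d)\in(0,1)$ with the following property. Suppose that every finitely supported probability measure on a metric space $E$ gives mass at least $1-\epsilon_0$ to some set $F$ with $L(F)\le\lambda$. Then $L(E)\lesssim\lambda$.
\end{lemma}

\begin{proof}
We may assume that $E$ is finite and $L=L(E)>0$. Let $g:E\to[0,L]^d$ be expanding. Let $\mu(\{x\})$ be $L^{-d}$ times the volume of the Voronoi region of $g(x)$ in $[0,L]^d$. Take $F$ for this measure, and an expanding map $h:F\to[0,\lambda]^d$.

For $x\notin F$ put $t(x)=\dist(g(x),g(F))$. Choose $x_1\notin F$ with $t_1=t(x_1)$ maximal, and let $X_1=\{x\notin F:|g(x)-g(x_1)|\le t_1\}$. Repeat with the remaining points to obtain a partition $E\setminus F=\bigcup X_i$. The open balls of radius $t_i/2$ about $g(x_i)$ are disjoint and miss the Voronoi regions of $g(F)$. Since $t_i\le\sqrt dL$, a fixed proportion of each ball lies in the cube. Hence $\sum t_i^d\lesssim\epsilon_0L^d$.

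Choose $y_i\in F$ with $|g(y_i)-g(x_i)|=t_i$. Then $|x-y_i|\le2t_i$ for $x\in X_i$. Apply Proposition \ref{p:spread} to the points $h(y)$, $y\in F$, with radius $0$, together with the points $h(y_i)$ with radius $3t_i$. Call the resulting points $z_y$ and $z_i$. Send $y\in F$ to $z_y$, and $x\in X_i$ to $z_i+g(x)-g(x_i)$.

This map is expanding on $F$ and on each $X_i$. Points $x\in X_i$ and $x'\in X_j$, $i\ne j$, have images at distance at least $|y_i-y_j|+2t_i+2t_j\ge|x-x'|$. Pairs in $X_i\times F$ are handled in the same way. Therefore $L\le C(\lambda+\epsilon_0^{1/d}L)$, and we choose $\epsilon_0$ so that $C\epsilon_0^{1/d}\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:metric}]
Let $\mu$ be a finitely supported probability measure on $E$. Choose a list of $N^d$ points whose empirical measure differs from $\mu$ by at most $\epsilon_0/2$ on every set, and arrange it optimally. The function $G(a)=\sum_{|b-a|=1}|x_a-x_b|$ has sum at most $N^{d-1}A(E)$. Let $\cM G$ be its Hardy--Littlewood maximal function. The usual telescoping of the Poincar\'e inequality on the grid, applied to the real function $c\mapsto|x_c-x_a|$, gives
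\[
|x_a-x_b|\lesssim|a-b|\big(\cM G(a)+\cM G(b)\big).
\]
By the weak type $(1,1)$ inequality, $\cM G\lesssim A(E)/N$ outside a set of at most $\epsilon_0N^d/2$ indices. The entries at the other indices form a set $F$ with $\mu(F)\ge1-\epsilon_0$ and $L(F)\lesssim A(E)$. Lemma \ref{l:big} gives $L(E)\lesssim A(E)$.

For the converse it suffices to arrange a list of points of $[0,L]^d$. Choose the arrangement $(u_a)$ that maximizes $\sum_a\langle u_a,a\rangle$. It is cyclically monotone, so $u_a\in\partial\phi(a)$ for a convex function $\phi$ \cite[Theorem 24.8]{Ro}. Replacing $\phi$ by the maximum of these supporting affine functions, we may take it $\sqrt dL$-Lipschitz. Put
\[
D(a)=\sum_{i=1}^d\big(\phi(a+2de_i)+\phi(a-2de_i)-2\phi(a)\big).
\]
The function $\phi(a+v)-\phi(a)-\langle u_a,v\rangle$ is convex and nonnegative. It is at most $D(a)$ at $v=\pm2de_i$, hence on $B(0,2)$. When $|a-b|=1$ it has the subgradient $u_b-u_a$ at $b-a$, so $|u_b-u_a|\le D(a)$. The $i$th term of $D$ telescopes to $O(L)$ along each grid line parallel to $e_i$. Thus $\sum_aD(a)\lesssim N^{d-1}L$.
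\end{proof}

\subsection{Cells}
Let $K$ be a compact doubling metric space with more than one point. By \cite[Theorem 2.1]{KRS} there are nested finite Borel partitions $\Delta_k$ of $K$ whose members $Q\in\Delta_k$ have centers $x_Q$ with
\[
K\cap B(x_Q,\ell(Q)/4)\subset Q\subset B(x_Q,2\ell(Q)),\qquad\ell(Q):=10^{-k}.
\]
We call these sets \emph{cells}. Cells of different generations are regarded as different, and inclusion between cells refers to descent. We start at the generation with $4\diam K\le10^{-k}<40\diam K$, which consists of one cell $Q_0=K$.

\section{Flat balls}

Put $r_k=10^{-k}$, and write $\pi_P$ for the orthogonal projection onto an affine plane $P$.

\begin{lemma}\label{l:flat}
There is $C_0=C_0(n)\ge1$ such that the following holds for $0<\epsilon\le1/C_0$. Let $F_0\supset F_1\supset\cdots$ be subsets of $\R^n$ with $\diam F_0\le4$. Suppose that for each $x\in F_k$ we are given a $d$-plane $P_{x,k}$, with projection $\pi_{x,k}$, and a number $a_k(x)\ge0$ such that
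\begin{enumerate}[(i)]
\item $\dist(x,P_{x,k})\le\epsilon r_k$;
\item $|\pi_{x,k}-\pi_{y,j}|\le a_k(x)r_k$ on $B(x,r_k)$ if $j\in\{k,k+1\}$, $y\in F_j$ and $|x-y|\le4r_k$;
\item $\sum_{j\le k}a_j(x)^2\le\epsilon^2$.
\end{enumerate}
Put $\rho(x)=\inf\{r_k:x\in F_k\}$. Then there is $p:F_0\to\R^d$ with
\[
\big||p(x)-p(y)|-|x-y|\big|\le C_0\epsilon\big(|x-y|+\rho(x)+\rho(y)\big).
\]
\end{lemma}

\begin{proof}
Assume first that $F_k$ is empty for large $k$. For $k\ge1$ take a maximal $r_k$-separated set $Y_k\subset F_k$. Take a partition of unity $(\theta_w)_{w\in Y_k}$ on $\cN_{r_k}(F_k)$ by $C/r_k$-Lipschitz functions, with $\theta_w$ supported in $B(w,3r_k)$. For $k=0$ use a single $w_0\in F_0$ and $\theta_{w_0}=1$. Put $\sigma_k=\sum_w\theta_w\pi_{w,k}$.

If $N$ is the last index with $x\in F_N$, define $x_{N+1}=x$ and $x_k=\sigma_k(x_{k+1})$ for $k=N,\dots,0$. By (ii), $|\sigma_k-\pi_{x,k}|\le a_k(x)r_k$ on $B(x,r_k)$. Downward induction and (i) then give
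\begin{equation}\label{e:track}
|x_k-x|\le3\epsilon r_k,\qquad\dist(x_k,P_{x,k})\le a_k(x)r_k\qquad(k\le N).
\end{equation}
Set $p(x)=x_0\in P_{w_0,0}$, and identify this plane with $\R^d$.

Fix $x,y$ and let $t=|x-y|+\rho(x)+\rho(y)$. If $t>r_2$, then \eqref{e:track} suffices. Otherwise choose $m$ with $r_{m+2}<t\le r_{m+1}$, so that $x,y\in F_{m+1}$. Let $\Pi_k$ be the linear part of $\pi_{x,k}$, and put
\[
v_k=x_k-y_k,\qquad T_k=|\Pi_kv_k|,\qquad n_k=|\Pi_k^\perp v_k|.
\]
By (i), (ii) and \eqref{e:track}, both $n_{m+1}$ and $\big|T_{m+1}-|x-y|\big|$ are $O(\epsilon t)$.

Let $k\le m$ and $c_k=a_k(x)+a_{k+1}(x)$. The points $z=x_{k+1}$ and $z'=y_{k+1}$ lie in $B(x,r_k)$. With $\Pi_w$ the linear part of $\pi_{w,k}$,
\[
v_k=\sum_w\big(\theta_w(z)-\theta_w(z')\big)(\pi_{w,k}z-z)+\sum_w\theta_w(z')\Pi_wv_{k+1}.
\]
Only boundedly many $w$ contribute. For these, (ii) and \eqref{e:track} give $|\pi_{w,k}z-z|\le2c_kr_k$, and show that $\Pi_w$ and $\Pi_{k+1}$ are within $c_k$ of $\Pi_k$. Applying $\Pi_k^\perp$ gives $n_k\lesssim c_k|v_{k+1}|$.

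The vector $\pi_{w,k}z-z$ lies in the range of $\Pi_w^\perp$, and $\|\Pi_k\Pi_w^\perp\|\le c_k$. Also $|\Pi_w^\perp v_{k+1}|\le n_{k+1}+2c_k|v_{k+1}|$. Applying $\Pi_k$ therefore gives
\[
|\Pi_kv_k-\Pi_kv_{k+1}|\lesssim c_k^2|v_{k+1}|+c_kn_{k+1}.
\]
Splitting $v_{k+1}$ along $\Pi_{k+1}$ shows that $\big||\Pi_kv_{k+1}|-T_{k+1}\big|\le c_k^2T_{k+1}+c_kn_{k+1}$. Altogether,
\[
n_k\lesssim c_k|v_{k+1}|,\qquad|T_k-T_{k+1}|\lesssim c_k^2|v_{k+1}|+c_kn_{k+1}.
\]
Suppose $|v_j|\le2t$ for $k<j\le m+1$. Since $\sum_{j\le m}c_j^2\le4\epsilon^2$, these inequalities give $|T_k-T_{m+1}|\lesssim\epsilon^2t$ and $n_k\lesssim\epsilon t$. Hence $\big||v_k|-|x-y|\big|\lesssim\epsilon t$, and in particular $|v_k|\le2t$. The induction reaches $k=0$, which is the claim.

In general, truncate the sequence $(F_k)$ at level $N$, keeping $w_0$ fixed. The resulting maps are uniformly bounded by \eqref{e:track}, and any pointwise cluster point as $N\to\infty$ will do.
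\end{proof}

Hypothesis (ii) will come from the following standard fact.

\begin{lemma}\label{l:planes}
Let $B=B(y,r)$, $0<\delta<1$, and suppose that $\nu(B\setminus\cN_{\delta r}(V))>\delta^nr^d$ for every $(d-1)$-plane $V$. Let $u\in\{2,q\}$, and let $P_1,P_2$ be $d$-planes with $\int_B\dist(z,P_i)^ud\nu\le b^ur^{u+d}$. Then $|\pi_{P_1}-\pi_{P_2}|\lesssim_\delta br$ on $B(y,50r)$.
\end{lemma}

\begin{proof}
By Chebyshev's inequality, all points of $B$ outside a set of mass at most $\delta^nr^d$ are within $h=C_\delta br$ of both planes. Among these points we can choose $z_0,\dots,z_d$ successively, each at distance at least $\delta r$ from the affine span of the earlier ones. Let $W$ be their span. The affine map $z-\pi_{P_i}z$ has size at most $h$ at each $z_j$, so its linear part has norm $O_\delta(h/r)$ along $W$. As $W$ and $P_i$ have the same dimension, the linear parts of $\pi_W$ and $\pi_{P_i}$ differ by $O_\delta(h/r)$. Their values at $z_0$ differ by at most $h$.
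\end{proof}

\section{The construction}\label{s:construction}

Let $\mu$ be a probability measure whose support $K\subset\R^n$ is compact and is not a point. For a cell $Q$ of $K$ put
\[
w(Q)=\ell(Q)\mu(Q)^\alpha,\qquad
\gamma(Q)=\ell(Q)^{-1}\inf_P\Big(\int_{B(x_Q,7\ell(Q))}\dist(x,P)^qd\mu\Big)^{\alpha}.
\]
Every cell has positive measure. Each of these balls lies in the triple of a dyadic cube of comparable size, and each cube is used boundedly often. Hence $\sum_Q\gamma(Q)\lesssim J(\mu)$.

\subsection{A stopping time argument}
Given a family $\cT$ of cells and $R\in\cT$, let $\Next(R)$ consist of the maximal cells of $\cT$ among the proper descendants of $R$. For $x\in R$ put $\rho_R(x)=\ell(I)$ if $x\in I\in\Next(R)$, and $\rho_R(x)=0$ if there is no such $I$.

\begin{proposition}\label{p:corona}
There is a family $\cT\ni Q_0$ of cells such that
\begin{enumerate}
\item $\sum_{R\in\cT}w(R)\lesssim\diam K+J(\mu)$;
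\item for each $R\in\cT$ there is a map $p_R:R\to B(0,C\ell(R))\subset\R^d$ with
\[
|x-y|\le|p_R(x)-p_R(y)|+C\big(\rho_R(x)+\rho_R(y)\big).
\]
\end{enumerate}
\end{proposition}

\begin{note}\label{n:constants}
We fix $\epsilon=1/(100C_0)$ first. Next we fix $\delta=10^{-m}\le\epsilon/8$, small enough for \eqref{e:D} below. Last we fix $\eta$, small in terms of $\delta$ and $\epsilon$. The constant in \eqref{e:packing} depends on neither $\delta$ nor $\eta$.
\end{note}

\begin{proof}
We define $\Next(R)$ for a given cell $R$, and obtain $\cT$ by iterating from $Q_0$. Let $\Gamma_R$ be the sum of $\gamma(Q)$ over the cells $Q\subset R$ contained in no cell of $\Next(R)$. We will prove (2) and
\begin{equation}\label{e:half}
\sum_{I\in\Next(R)}w(I)\le\tfrac12w(R)+C\Gamma_R .
\end{equation}
Each cell contributes to one $\Gamma_R$ only, so summing \eqref{e:half} over the generations of $\cT$ gives (1).

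The quantities $w$ and $\gamma$ scale in the same way under dilations and under multiplication of $\mu$ by a constant. So assume that $R\in\Delta_0$ and $\mu(R)=1$, and put $\nu=\mu|_R$. For $x\in R$ and $k\ge0$, let $P_{x,k}$ be a $d$-plane minimizing $\int_{B(x,r_k)}\dist(\cdot,P)^qd\nu$, and define $b_k(x)\ge0$ by
\[
b_k(x)^qr_k^{q+d}=\inf_P\int_{B(x,5r_k)}\dist(\cdot,P)^qd\nu .
\]
Since $2d/q=d-1$,
\begin{equation}\label{e:bgamma}
b_k(x)^2r_k^d\le\gamma(Q)\qquad(x\in Q\in\Delta_k).
\end{equation}
At step $k$ we consider three conditions on $x$:
\begin{itemize}
\item[(D)] $\nu\big(B(x,r_k)\setminus\cN_{\delta r_k}(V)\big)\le\delta^nr_k^d$ for some $(d-1)$-plane $V$;
\item[(S)] $\sum_{j\le k}b_j(x)^2>\eta^2$;
\item[(F)] $\dist(x,P_{x,k})>\epsilon r_k$.
\end{itemize}
We remove cells from $R$ in steps $k=0,1,\dots$. At step $k$, as long as some remaining point satisfies (D) or (S), select one such point $x_i$, put $t_i=r_k$, and remove all remaining cells of $\Delta_{k+m}$ that meet $B(x_i,t_i/2)$. After that, remove all remaining cells of $\Delta_{k+m}$ that contain a point satisfying (F). The removed cells are disjoint, and they form $\Next(R)$. Let $F_k$ be the set remaining after step $k$.

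\emph{Proof of (2).} Points of $F_k$ fail all three conditions at steps $0,\dots,k$. Let $x\in F_k$, and let $y,j$ be as in Lemma \ref{l:flat}(ii). Then $B(y,r_j)\subset B(x,5r_k)$. Lemma \ref{l:planes} compares $P_{y,j}$, and likewise $P_{x,k}$, with a plane that attains $b_k(x)$. So (ii) holds with $a_k(x)=C_\delta b_k(x)$. With $\eta=\epsilon/C_\delta$, Lemma \ref{l:flat} gives $p:F_0\to\R^d$ such that
\begin{equation}\label{e:p}
\big||p(x)-p(y)|-|x-y|\big|\le\tfrac1{100}\big(|x-y|+\rho(x)+\rho(y)\big),
\end{equation}
where $\rho=10\rho_R/\delta$. Let $p_R$ be a suitable translate of $2p$ on $F_0$, and $0$ elsewhere. This proves (2), because $\rho_R=\delta$ off $F_0$ and $\diam R\le4$.

\emph{Packing of the selected points.} Distinct selected points satisfy $|x_i-x_j|>\max(t_i,t_j)/2$. Boundedly many are selected at step $0$. The others lie in $F_0$ and have $\rho(x_i)=10t_i$, so by \eqref{e:p} the map $p$ is $2$-bi-Lipschitz on them. In particular the balls $B(p(x_i),t_i/8)$ are disjoint. Comparing volumes in $\R^d$, we get for every cell $Q\subset R$
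\begin{equation}\label{e:packing}
\sum_{x_i\in Q,\ t_i\le\ell(Q)}t_i^d\lesssim\ell(Q)^d .
\end{equation}

\emph{Proof of \eqref{e:half}.} Let $U_i\subset B(x_i,t_i)$ be the union of the cells removed when $x_i$ is selected. There are $O(\delta^{-n})$ such cells, each of side $\delta t_i$.

Suppose $x_i$ satisfies (D). Then $O(\delta^{1-d})$ of these cells meet $\cN_{\delta t_i}(V)$, and the others have total mass at most $\delta^nt_i^d$. By \eqref{e:holder} and $\alpha\ge1/d$, their total weight $w$ is
\[
\lesssim\delta^{1/d}t_i\nu(U_i)^\alpha+\delta^{1-n/d}t_i(\delta^nt_i^d)^\alpha\le\delta^{1/d}t_i\nu(U_i)^\alpha+\delta t_i^d .
\]
The $U_i$ are disjoint. By \eqref{e:holder} and \eqref{e:packing}, the sum over all such $i$ is at most
\begin{equation}\label{e:D}
C\delta^{1/d}\le\tfrac14 .
\end{equation}

Let $\mathcal S$ be the set of $i$ for which $x_i$ satisfies (S). For $i\in\mathcal S$, \eqref{e:bgamma} gives $\eta^2\le\sum\gamma(Q)\ell(Q)^{-d}$, summed over the cells with $x_i\in Q\subset R$ and $\ell(Q)\ge t_i$. All of these cells contribute to $\Gamma_R$. Multiplying by $t_i^d$ and using \eqref{e:packing}, we get $\sum_{\mathcal S}t_i^d\lesssim\eta^{-2}\Gamma_R$. By \eqref{e:holder}, the cells removed for these points have total weight at most $C_\delta\Gamma_R^{1/d}\le\frac14+C'_\delta\Gamma_R$.

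Finally, let $I$ be removed at step $k$ because $x\in I$ satisfies (F), and let $x\in Q\in\Delta_k$. All points of $I$ lie in $B(x,r_k)$ and are at distance at least $\epsilon r_k/2$ from $P_{x,k}$. Hence $w(I)\lesssim\gamma(Q)$. The cell $Q$ contributes to $\Gamma_R$ and arises from $O(\delta^{-n})$ cells $I$. Adding the three estimates proves \eqref{e:half}.
\end{proof}

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:measure}}

\begin{proposition}\label{p:most}
For $0<\theta<1$ there is a Borel set $G\subset K$ with $\mu(G)\ge1-\theta$ and $L(G)\lesssim\theta^{-1}(\diam K+J(\mu))$.
\end{proposition}

\begin{proof}
For $x\in R\in\cT$, let $\Phi_R(x)$ be the sum of $\ell(I)\mu(I)^{-1/d}$ over all $I\in\cT$ with $x\in I\subset R$. Then $\int\Phi_{Q_0}d\mu=\sum_\cT w$. Put $\lambda=\theta^{-1}\sum_\cT w$ and $G=\{\Phi_{Q_0}\le\lambda\}$, so that $\mu(G)\ge1-\theta$.

Let $X\subset G$ be finite. For $R\in\cT$ meeting $X$, put $s_R=s(X\cap R,\ell(R))$. Partition $X\cap R$ into its nonempty intersections with the cells $I\in\Next(R)$, with radii $\ell(I)$, and the remaining single points, with radii tending to $0$. Evaluating $p_R$ at one point of each part verifies the hypothesis of Proposition \ref{p:pack}(b). Hence, with $C_1=C_1(n)$,
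\[
s_R\le\Big(\sum_I(s_I+C_1\ell(I))^d\Big)^{1/d}+C_1\ell(R).
\]
We claim that
\[
s_R+C_1\ell(R)\le2C_1\mu(R)^{1/d}\max_{X\cap R}\Phi_R .
\]
This holds when $X\cap R$ is a point, and so for all small $R$. It passes from the cells $I$ to $R$, because $\sum\mu(I)\le\mu(R)$ and $\Phi_I=\Phi_R-\ell(R)\mu(R)^{-1/d}$ on $I$. Taking $R=Q_0$ and using \eqref{e:Ls} gives $L(X)\lesssim\lambda$. Now apply Proposition \ref{p:corona}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Combine Proposition \ref{p:most}, for $\theta=\epsilon_0$, with Lemma \ref{l:big}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:measure}]
It suffices to cover $F=\{j_\mu\le\lambda\}\cap B(0,\lambda)$ for each $\lambda$. The cubes $3Q$ split into $3^n$ families of nested partitions. By martingale convergence, for almost every $x\in F$ we have $\mu(F\cap3Q)/\mu(3Q)\to1$ as $3Q\ni x$ shrinks. So almost all of $F$ is covered by countably many compact sets $F'$, each with a constant $c>0$ such that $\mu(F\cap3Q)\ge c\mu(3Q)$ whenever $\ell(Q)\le1$ and $3Q$ meets $F'$. For $\mu'=\mu|_{F'}$,
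\[
\sum_{\ell(Q)\le1}\beta_{\mu'}(Q)^2\ell(Q)\le c^{-1}\int_Fj_\mu\,d\mu<\infty .
\]
The larger cubes contribute a convergent geometric series, since $F'$ is bounded. Thus $J(\mu')<\infty$. Apply Proposition \ref{p:most} to the normalization of $\mu'$ and let $\theta\to0$.
\end{proof}

\section{The converse in scale invariant form}

Theorem \ref{t:main} shows that (b) implies (a) in Theorem \ref{t:uniform}. Here we prove the other implication. All cubes in this section are dyadic.

\begin{lemma}\label{l:carleson}
Let $c_Q\ge0$ satisfy $\sum_{Q\subset R}c_Q\ell(Q)^d\le\ell(R)^d$ for all cubes $R\subset\R^n$, and put $v=\sum_Qc_Q\ell(Q)^d$. Then $\sum_Qc_Q\ell(Q)\mu(3Q)^\alpha\lesssim v^{1/d}$ for every probability measure $\mu$.
\end{lemma}

\begin{proof}
By Vitali's covering lemma, the cubes with $\mu(3Q)>t\ell(Q)^d$ satisfy $\sum c_Q\ell(Q)^d\lesssim\min(v,1/t)$. The sum in question is therefore $\lesssim\int_0^\infty t^{\alpha-1}\min(v,1/t)\,dt\lesssim v^{1/d}$.
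\end{proof}

Call $\Gamma\subset\R^n$ \emph{$H$-simple} if it is a union of at most $H$ sets, each $H$-bi-Lipschitz to a subset of $\R^d$.

\begin{lemma}\label{l:simple}
If $\Gamma$ is $H$-simple, then $J(\Gamma)\lesssim_H\diam\Gamma$.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is finite. We may also increase $n$, since projecting planes back to $\R^n$ does not increase their distance from points of $\Gamma$. We use two results of David and Semmes \cite{DS}. First, if $n\ge2d+1$, a bi-Lipschitz map from a compact subset of $\R^d$ into $\R^n$ extends to a bi-Lipschitz map of $\R^d$, with controlled constant (Proposition 17.4 there). So $\Gamma$ lies in a union $\Sigma$ of at most $H$ bi-Lipschitz images of $\R^d$, and $\Sigma$ is uniformly rectifiable.

Second, uniformly rectifiable sets satisfy the geometric lemma. Namely, when $3Q$ meets $\Sigma$, define $b_Q$ and a $d$-plane $P_Q$ by
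\[
b_Q^2\ell(Q)^{d+2}=\min_P\int_{\Sigma\cap9Q}\dist(\cdot,P)^2d\mathcal H^d=\int_{\Sigma\cap9Q}\dist(\cdot,P_Q)^2d\mathcal H^d .
\]
Then $\sum_{Q\subset R}b_Q^2\ell(Q)^d\lesssim_H\ell(R)^d$ for all $R$.

By Ahlfors regularity, Lemma \ref{l:planes} applies to $\mathcal H^d|_\Sigma$ on all balls centered on $\Sigma$, with $\delta=\delta(H)$. Given $y\in\Sigma\cap3Q$, compare $P_Q$ successively with the planes of the cubes of side $\ell(Q),\ell(Q)/2,\dots$ that contain $y$. This and the Cauchy--Schwarz inequality give
\[
\dist(y,P_Q)^2\lesssim_H\Big(\sum_{Q'}b_{Q'}\ell(Q')\Big)^2\lesssim\ell(Q)^{1/2}\sum_{Q'}b_{Q'}^2\ell(Q')^{3/2},
\]
where $Q'$ ranges over cubes with $y\in3Q'$ and $\ell(Q')\le\ell(Q)$. For a probability measure $\mu$ on $\Gamma$, the triangle inequality in $L^{q/2}(\mu)$ yields
\[
\beta_\mu(Q)^2\ell(Q)\lesssim_H\sum_{Q'\subset9Q,\ \ell(Q')\le\ell(Q)}\Big(\frac{\ell(Q')}{\ell(Q)}\Big)^{1/2}b_{Q'}^2\ell(Q')\mu(3Q')^\alpha .
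\]
Sum over $\ell(Q)\le\diam\Gamma$. Then apply Lemma \ref{l:carleson} to a multiple of $b_{Q'}^2$, restricted to the cubes with $\ell(Q')\le\diam\Gamma$ and $3Q'\cap\Gamma\ne\varnothing$. The result is $O_H(\diam\Gamma)$. The larger cubes contribute $O(\diam\Gamma)$.
\end{proof}

The next lemma is Jones's decomposition \cite{Jo1}, with the additional information that the exceptional set stays near the bi-Lipschitz pieces.

\begin{lemma}\label{l:cover}
Let $f:\R^d\to\R^n$ be $1$-Lipschitz and $0<\delta<1$. There are $H=H(\delta,n)$, an $H$-simple set $\Gamma\subset f([0,1)^d)$, and cubes $S_i\subset\R^n$ covering $f([0,1)^d)\setminus\Gamma$, such that
\[
\sum\ell(S_i)^d\lesssim\delta,\qquad\dist(S_i,\Gamma)\le H\ell(S_i).
\]
\end{lemma}

\begin{proof}
Let $c=c(n)$ be small. Call a cube $I\subset\R^d$ \emph{thin} if $f(I)$ lies within $\delta\ell(I)$ of a $(d-1)$-plane. Call it \emph{bad} if $\ell(I)>1$, or if no affine map is within $c\delta\ell(I)$ of $f$ on $3I$. By Dorronsoro's theorem \cite{Do} and the Lipschitz bound, the sum of the volumes of the bad cubes in $[0,1)^d$ is $O_\delta(1)$.

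The \emph{stopping cubes} are the maximal cubes in $[0,1)^d$ that are thin or have at least $h$ bad ancestors in $[0,1)^d$. Choose $h=h(\delta,n)$ so that those of the second kind have total volume at most $\delta$. Let $Z$ consist of the centers of the stopping cubes and the points of $[0,1)^d$ lying in none of them. Put $\Gamma=f(Z)$. Cover the image of each thin stopping cube $I$ by the $O(\delta^{1-d})$ cubes of side about $\delta\ell(I)$ that it meets. Cover the image of every other stopping cube $I$ by the $O(1)$ cubes of side $\ell(I)$ that it meets. These are the $S_i$.

It remains to show that $\Gamma$ is $H$-simple. Call a pair of distinct cubes $I,I'\subset[0,1)^d$ of equal side \emph{marked} if $I'\subset5I$ and both grandparents are bad and lie in no stopping cube. Each point belongs to $O(h)$ marked pairs.

Suppose that distinct $z,z'\in Z$ satisfy $|f(z)-f(z')|\le c\delta|z-z'|$. Let $I\ni z$ and $I'\ni z'$ have side $\ell$, where $\ell\le\|z-z'\|_\infty<2\ell$. A stopping cube centered at $z$ has side less than $4\ell$, so the grandparent of $I$ lies in no stopping cube. If that grandparent were not bad, its affine approximation would have derivative $O(c\delta)$ in the direction of $z-z'$. It would then be thin, which is impossible. The same holds for $I'$, so the pair is marked.

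Give every point an empty binary word, and go through the marked pairs in order of decreasing size. When $(I,I')$ is reached, the words are constant on $I$ and on $I'$. Append at most one digit to each of these two words so that neither is a prefix of the other. The final words have length $O(h)$. On points of $Z$ with the same final word we have $|f(z)-f(z')|\ge c\delta|z-z'|$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniform}]
Assume (a) with constant $\Lambda\ge1$. We may assume that $E$ is finite, so that the best constant $J_*$ in (b) is finite. Let $\mu$ be a probability measure on $E\cap B$, where $B$ has radius $r$. After a dyadic dilation, $1/4<\Lambda r\le1/2$. Then $E\cap B\subset f([0,1)^d)$ for a $1$-Lipschitz map $f$.

Apply Lemma \ref{l:cover}, and keep finitely many $S_i$ that cover $(E\cap B)\setminus\Gamma$. As long as some cube $R$ has $\sum_{S_i\subset R}\ell(S_i)^d>\ell(R)^d$, replace these $S_i$ by $R$. This process ends, preserves the conclusions of the lemma, and leaves the $S_i$ disjoint.

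Call $Q$ \emph{small} if $3Q$ meets some $S_i$ with $\ell(S_i)\ge\ell(Q)$. Then $Q$ lies in a cube $R\subset3S_i$ with $\ell(R)=\ell(S_i)$. For such $R$,
\[
\sum_{Q\subset R}\beta_\mu(Q)^2\ell(Q)\le J(\mu|_{3R})\lesssim J_*\ell(R)\mu(3R)^\alpha .
\]
Up to a factor depending on $n$, the indicator of this family of cubes $R$ satisfies the hypothesis of Lemma \ref{l:carleson}, with $v\lesssim\delta$. So the small cubes contribute $O(\delta^{1/d}J_*)$ to $J(\mu)$.

Move each point of $E\cap B\cap S_i$ to a point of $\Gamma$ at distance $O_\delta(\ell(S_i))$. This carries $\mu$ to a probability measure $\nu$ on $\Gamma$. If $Q$ is not small, the points of $3Q$ move into $3\hat Q$, where $\hat Q$ is the ancestor of $Q$ of a fixed order depending on $\delta$. By the triangle inequality in $L^q$,
\[
\beta_\mu(Q)^2\ell(Q)\lesssim_\delta\beta_\nu(\hat Q)^2\ell(\hat Q)+\sum_{S_i\cap3Q\ne\varnothing}\frac{\ell(S_i)^2}{\ell(Q)}\mu(S_i)^\alpha .
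\]
The sum over these $Q$ is $\lesssim_\delta J(\nu)+\sum_i\ell(S_i)\mu(S_i)^\alpha\lesssim_\delta1$, by Lemma \ref{l:simple} and \eqref{e:holder}. We conclude that $J_*\le C\Lambda(\delta^{1/d}J_*+C_\delta)$. A small choice of $\delta=\delta(\Lambda,n)$ finishes the proof.
\end{proof}

\section{Trees and the Heisenberg group}

\subsection{Two estimates for trees}

\begin{lemma}\label{l:treelower}
Let $T$ be a metric tree, $Y$ a doubling metric space, and $\phi:T\to Y$ a $1$-Lipschitz map. Then $M(\phi(X))\lesssim L(X)$ for every $X\subset T$.
\end{lemma}

\begin{proof}
Lift a finitely supported probability measure $\mu'$ on $\phi(X)$ to such a measure $\mu$ on $X$. Radii exceeding the diameter of the support of $\mu$ contribute at most $\diam X\lesssim L(X)$. So we may assume that $X$ is the support of $\mu$ and that $T$ is the finite tree spanned by $X$. Choose a root $o\in X$, and let $m(v)$ be the mass of the subtree below $v\in T$, including $v$. We first show that
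\begin{equation}\label{e:treecost}
\int_Tm^\alpha\,d\mathcal H^1\lesssim L(X).
\end{equation}

Let $g:X\to[0,L(X)]^d$ be expanding. Take as vertices the points of $X$ and the branch points. For a vertex $v$, let $U(v)$ be the union of the balls $B(g(x),|x-v|)$ over $x\in X$ below $v$, and put $u(v)=|U(v)|^{1/d}$. For the children $v'$ of $v$, the sets $U(v')+B(0,|v-v'|)$ lie in $U(v)$. They overlap in null sets because $g$ is expanding. The Brunn--Minkowski inequality gives $u(v)^d\ge\sum_{v'}(u(v')+c|v-v'|)^d$ with $c=c(d)>0$. By \eqref{e:holder},
\[
u(v)m(v)^\alpha\ge\sum_{v'}\big(u(v')+c|v-v'|\big)m(v')^\alpha .
\]
Iterating from the root, where $u(o)\lesssim L(X)$, proves \eqref{e:treecost}.

For $i\ge1$, each component of $\{2^{-i}<m\le2^{1-i}\}$ is an arc $\sigma$ directed away from $o$, possibly a point. We say that it has level $i$, and denote its length by $|\sigma|$. By \eqref{e:treecost},
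\begin{equation}\label{e:arcs}
\sum_i\sum_{\sigma\text{ of level }i}2^{-i\alpha}|\sigma|\lesssim L(X).
\end{equation}
Let $\lambda_i(x)$ be the length of the part of the path $[o,x]$ that has level $i$. This part lies in one arc.

For each dyadic number $r\le\diam X$, partition $Y$ into sets $P$ of diameter at most $r$ so that each ball of radius $r$ meets $O(1)$ of them. We use the inequality $t^\alpha\lesssim\sum_{j\ge0}2^{j/d}\min(t,2^{-j})$ for $0\le t\le1$; such decompositions of a concave cost are familiar in network design \cite{GE}. It bounds the integral in the definition of $M$ by a multiple of
\[
\sum_rr\sum_P\mu'(P)^\alpha\lesssim\sum_{j\ge0}2^{j/d}\sum_rr\sum_P\min(\mu'(P),2^{-j}).
\]
The innermost sum is subadditive in the measure. For fixed $j$ and $r$, divide $X$ into three classes.

The first class consists of the $x$ with $\sum_{i>j}\lambda_i(x)>r$. Its total contribution is
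\[
\lesssim\sum_j2^{j/d}\sum_{i>j}\int\lambda_i\,d\mu\lesssim\sum_i2^{i/d}\sum_{\sigma\text{ of level }i}2^{-i}|\sigma|,
\]
which is bounded by \eqref{e:arcs}.

The second class consists of the other $x$ for which $\lambda_i(x)>r/(j-i+1)^2$ for some $i\le j$. Take the largest such $i$, and assign $x$ to the corresponding arc $\sigma$. Put $h=j-i$. The points assigned to $\sigma$ lie within $3r$ of it and have mass at most $2^{1-i}$, and there are none unless $r<(h+1)^2|\sigma|$. For fixed $\sigma$ and $j$, their contribution is
\[
\lesssim2^{j/d}\sum_{r<(h+1)^2|\sigma|}\min\big(r2^{-i},(r+|\sigma|)2^{-j}\big)\lesssim(h+1)^22^{-h\alpha}\,2^{-i\alpha}|\sigma| .
\]
Sum over $h$ and use \eqref{e:arcs}.

The remaining points lie within $3r$ of $o$. They contribute $\lesssim\sum_j2^{-j\alpha}\sum_rr\lesssim\diam X$.
\end{proof}

Now let $X$ be a finite doubling space with more than one point. Take its cells down to a generation in which all cells are single points. Join each cell $Q$ to its children by edges of length $2\ell(Q)$. This gives a metric tree $T_X$. Its set of leaves $X'$ corresponds to $X$, and $Q\mapsto x_Q$ is $1$-Lipschitz on its vertices.

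\begin{lemma}\label{l:treeupper}
$L(X')\lesssim M(X)$.
\end{lemma}

\begin{proof}
Define $\sigma(Q)=C\ell(Q)+(\sum_{Q'}\sigma(Q')^d)^{1/d}$ recursively, the sum being over the children of $Q$. There are boundedly many children. If $C$ is large, Proposition \ref{p:pack}(a) shows that the set $X'_Q$ of leaves below $Q$ has $s(X'_Q,\ell(Q))\le\sigma(Q)$. So $L(X')\lesssim\sigma(Q_0)$.

Define a probability measure $\mu$ by dividing the mass of each cell among its children in proportion to $\sigma(Q')^d$. This gives equality in \eqref{e:holder} at every vertex, so $\sigma(Q_0)=C\sum_Q\ell(Q)\mu(Q)^\alpha$.

Fix a generation, of side $\ell$, and let $Q^*$ be the union of its cells within distance $\ell$ of $Q$. By doubling, $\sum\mu(Q^*)^\alpha\lesssim\sum\mu(Q)^\alpha$. So for small $c$ the cells with $\mu(Q)\ge c\mu(Q^*)$ carry at least half of $\sum\mu(Q)^\alpha$. Therefore
\begin{equation}\label{e:cellsballs}
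\sum_{\ell(Q)=\ell}\mu(Q)^\alpha\lesssim\int\mu(B(x,t))^{-1/d}d\mu(x)\qquad(0<t\le\ell).
\end{equation}
Integrate over $\ell/400<t<\ell/40$ and sum over the generations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:heis}]
Wenger and Young \cite[Theorem 5 and the remark following it]{WY} proved that every $1$-Lipschitz $f:[0,L]^d\to\H$ factors as $\phi\circ\psi$, where $\psi$ maps into a metric tree and $\phi,\psi$ are $1$-Lipschitz. The space $\H$ is doubling. If $E\subset f([0,L]^d)$, Lemma \ref{l:treelower} with $X=\psi([0,L]^d)$ gives $M(E)\lesssim L$.

Conversely, let $M(E)<\infty$ and let $X\subset E$ be finite. By Lemma \ref{l:treeupper}, a $1$-Lipschitz map takes a subset of $[0,CM(E)]^d$ onto the leaves of $T_X$. Compact metric trees are injective metric spaces, so this map has a $1$-Lipschitz extension from the cube into $T_X$. Since $\H$ is geodesic, $Q\mapsto x_Q$ extends to a $1$-Lipschitz map $T_X\to\H$. The composition covers $X$. Let $X$ increase to a dense subset of $E$ and apply the Arzel\`a--Ascoli theorem.
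\end{proof}

\subsection{Sharpness in Euclidean space}

\begin{cor}\label{c:tree}
Suppose $E\subset\R^n$ is bi-Lipschitz to a subset of a metric tree. Then $L(E)$, $\diam E+J(E)$ and $M(E)$ are comparable, with constants depending on $n$ and the distortion.
\end{cor}

\begin{proof}
We have $\beta_\mu(Q)^2\lesssim\mu(3Q)^\alpha$, and the proof of \eqref{e:cellsballs} applies to dyadic cubes. Hence $\diam E+J(E)\lesssim M(E)$. Lipschitz maps into $\R^n$ extend from subsets of a tree, so $M(E)\lesssim L(E)$ by Lemma \ref{l:treelower}. Theorem \ref{t:main} gives the remaining inequality.
\end{proof}

\begin{proposition}\label{p:example}
There are probability measures $\mu_1,\mu_2$ with compact supports $E_1,E_2\subset\R^{d+1}$ such that, for $B=B(x,r)$ with $x\in E_i$ and $0<r\le1$,
\[
\mu_i(B)\approx r^d\log^2(e/r),\qquad\inf_P\frac1{\mu_i(B)}\int_B\dist(y,P)\,d\mu_i(y)\approx r .
\]
Moreover $L(E_1)<\infty$ and $J(E_1)=\infty$, while $\mu_2$ vanishes on every Lipschitz image of $[0,1]^d$.
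\end{proposition}

\begin{proof}
Let $F\subset\R^2$ be the four-corner Cantor set whose $k$th stage has $4^k$ squares of side $4^{-k}(k+1)^{-2}$. Put $E_1=F\times[0,1]^{d-1}$. Let $E_2$ be the corner Cantor set in $\R^{d+1}$ whose $k$th stage has $2^{(d+1)k}$ cubes of side $t_k$, where $t_k^d=2^{-(d+1)k}(k+1)^{-2}$. Use the equidistributed measures on $F$ and $E_2$, and Lebesgue measure on $[0,1]^{d-1}$.

In both constructions the ratios of successive sides stay in a compact subset of $(0,1/2)$. This gives the estimate for $\mu_i(B)$. It also shows that $B$ contains $d+2$ points of $E_i\cap B(x,r/2)$ spanning a simplex of width $\gtrsim r$, which gives the second estimate. Consequently $J(\mu_1)\gtrsim\sum_kk^{-2/d}=\infty$, and discretizing $\mu_1$ gives $J(E_1)=\infty$.

The diagonals of the squares of the first $k$ stages of $F$ form a connected set of length $O(\sum_j(j+1)^{-2})$. So $F$ lies on a rectifiable curve, and $L(E_1)<\infty$.

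Let $G\subset E_2$ be compact with $\mu_2(G)>0$. In each cube of stage $k$, move the mass of $\mu_2|_G$ to one point of $G$, and normalize. Testing $M(G)$ with these measures and letting $k\to\infty$ gives $M(G)=\infty$, because $\int_0r^{-1}\log^{-2/d}(e/r)\,dr$ diverges. The set $E_2$ is bi-Lipschitz to an ultrametric space, hence to a subset of a tree. By Corollary \ref{c:tree}, $L(G)=\infty$.
\end{proof}

\section*{PART B}

\section{Packing estimates in $\R^d$}

We use two ways of separating the parts $X_1,\dots,X_N$ of a finite metric space $X$. The first spends volume and keeps the parameter $\rho$ fixed. The second spends no volume and increases $\rho$.

\begin{lemma}\label{l:cut}
$s(X,\rho)^d\le\sum_i\big(s(X_i,\rho)+4\diam X+8\rho\big)^d$.
\end{lemma}

\begin{proof}
We claim that if $s,t>0$ and $S$ is bounded with $|S|\ge(s+4t)^d$, then there is $S'\subset S$ with
\[
|S'|=s^d,\qquad|S\cap\cN_t(S')|\le(s+4t)^d .
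\]
Put $h=s+2t$. Take a grid of cubes of side $h$, and call the concentric cubes of side $s$ their cores. Averaging over translations, we may assume that the cores contain at least the proportion $(s/h)^d$ of $S$. List the cubes that meet $S$ in positive measure by decreasing value of $|S\cap\text{core}|/|S\cap\text{cube}|$. Then in every initial segment of the list the cores contain at least that same proportion.

Form $S'$ by taking the sets $S\cap\text{core}$ in order until the volume $s^d$ is reached, using only a sub-box $W$ of the last core. Then $|\cN_t(W)\setminus W|\le h^d-s^d$, and the $t$-neighborhoods of the earlier cores lie in their cubes. So
\[
|S\cap\cN_t(S')|\le(h/s)^d|S'|+h^d-s^d=2h^d-s^d\le(s+4t)^d,
\]
the last step by convexity. This proves the claim.

Now let $t=\diam X+2\rho$, $s_i>s(X_i,\rho)$ and $|S|\ge\sum(s_i+4t)^d$. Apply the claim repeatedly, each time deleting $\cN_t(S')$ from $S$. We obtain sets $S_i\subset S$ with $|S_i|=s_i^d$ and mutual distances at least $t$. Expanding maps $X_i\to\cN_\rho(S_i)$ combine to an expanding map $X\to\cN_\rho(S)$.
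\end{proof}

Taking the $X_i$ to be points shows that $s(X,\rho)$ is finite. Proposition \ref{p:pack}(a) follows from Lemma \ref{l:cut} and Minkowski's inequality.

Let $S\subset\R^d$ be bounded and measurable, and let $z_i\in\R^d$ and $m_i>0$ with $\sum m_i\le|S|$. By Brenier's theorem \cite{Br}, the gradient of a convex function carries Lebesgue measure on $S$ to a multiple of $\sum m_i\delta_{z_i}$. Gradients of convex functions are monotone. So there are disjoint $S_i\subset S$ with $|S_i|=m_i$ and $\langle u-v,z_i-z_j\rangle\ge0$ for $u\in S_i$, $v\in S_j$. (If some $z_i$ coincide, divide their common preimage.) It follows that
\begin{equation}\label{e:minty}
\dist(S_i+z_i,S_j+z_j)\ge|z_i-z_j| .
\end{equation}

\begin{lemma}\label{l:slide}
Let $r_i>0$, and let $z_i$ lie in a ball of radius $R$ in $\R^d$. Suppose $|z_i-z_j|\ge|x-y|+r_i+r_j$ whenever $i\ne j$, $x\in X_i$ and $y\in X_j$. Then
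\[
s\big(X,R+\max r_i\big)^d\le\sum_is(X_i,r_i)^d .
\]
\end{lemma}

\begin{proof}
Center the ball at $0$. Given $m_i>s(X_i,r_i)^d$ and $S$ with $|S|\ge\sum m_i$, take the sets $S_i$ above. By \eqref{e:minty}, expanding maps $X_i\to\cN_{r_i}(S_i+z_i)$ combine to an expanding map of $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:spread}]
After enlarging the radii, translating and scaling, we may assume that $p_i\in[0,1)^d$, that the $r_i$ are powers of $2$, and that $\sum r_i^d\le1$. We must find $z_i$ with $|z_i|\lesssim1$.

\emph{Step 1: reducing the overlap.} Apply \eqref{e:minty} with $S=[0,1)^d$, the points $p_i$, and $m_i=r_i^d$. The sets $W_i=S_i+p_i\subset[0,2)^d$ are disjoint. Choose $w_i\in W_i$ independently and uniformly at random. Then $|w_i-w_j|\ge|p_i-p_j|$. Let $I_i$ be the dyadic cube of side $r_i$ containing $w_i$, and put $\Theta=\sum_i\mathbf 1_{I_i}$.

For $h\ge0$, with $\cM$ the dyadic maximal operator,
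\[
\int(\mathbb E\Theta)\,h\le\sum_i\int_{W_i}\cM h\le\int_{[0,2)^d}\cM h\lesssim\|h\|_{2d/(2d-1)} .
\]
So $\|\mathbb E\Theta\|_{2d}\lesssim1$. At each point $\Theta$ is a sum of independent Bernoulli variables, so $\mathbb E(\Theta^{2d})\lesssim1+(\mathbb E\Theta)^{2d}$. We may therefore fix the $w_i$ so that $\int\Theta^{2d}\lesssim1$.

Give $Y=\{1,\dots,N\}$ the metric in which $i\ne j$ have distance $|w_i-w_j|+r_i+r_j$. It suffices to prove that $L(Y)\lesssim1$. Say that $Z\subset Y$ \emph{sits in} a dyadic cube $I$ if $I_i\subset I$ for all $i\in Z$. In that case $\diam Z\lesssim\ell(I)$.

\emph{Step 2: disjoint cubes.} If sets $Z_k$ sit in disjoint dyadic cubes $K_k\subset I$, then
\begin{equation}\label{e:disjoint}
s\Big(\bigcup Z_k,\ell(I)\Big)\le\Big(\sum s(Z_k,\ell(K_k))^d\Big)^{1/d}+C\ell(I).
\end{equation}
Indeed, the centers $c_k$ of the cubes satisfy $|c_k-c_l|\ge(\ell(K_k)+\ell(K_l))/2$. So the points $(\sqrt d+5)c_k$ satisfy the hypothesis of Lemma \ref{l:slide}, with radii $\ell(K_k)$. Divide $I$ into a bounded number of equal dyadic subcubes. If these are small enough, Lemma \ref{l:slide} merges the $Z_k$ whose cubes lie in a given subcube, with parameter at most $\ell(I)$. Only boundedly many $K_k$ lie in no subcube. Proposition \ref{p:pack}(a) now gives \eqref{e:disjoint}.

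\emph{Step 3: nested cubes.} Write $i\preceq j$ if $I_i\subsetneq I_j$, or if $I_i=I_j$ and $i\le j$. This makes $Y$ a forest. The set $Z_j=\{i:i\preceq j\}$ sits in $I_j$, and the children of $j$ have disjoint cubes. Put $\sigma_j=s(Z_j,r_j)$. By \eqref{e:disjoint}, followed by Proposition \ref{p:pack}(a) to add the point $j$,
\[
\sigma_j\le\Big(\sum_{i\text{ child of }j}\sigma_i^d\Big)^{1/d}+Cr_j .
\]
Give the roots depth $1$. The cubes of depth $m$ are disjoint and lie in $\{\Theta\ge m\}$, so their total volume is $O(m^{-2d})$. Applying Minkowski's inequality at each depth, we get
\[
\Big(\sum_{j\text{ root}}\sigma_j^d\Big)^{1/d}\lesssim\sum_{m\ge1}m^{-2}\lesssim1 .
\]
Finally, \eqref{e:disjoint} with $I=[0,2)^d$ and \eqref{e:Ls} give $L(Y)\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pack}(b)]
Constants in this proof may depend on $\Lambda$. Let $r'=cr$, where $c=c(d,\Lambda)$ is small. Call $i$ \emph{large} if $r_i>r'$. Partition $B(0,\Lambda r)$ into boundedly many pieces of diameter at most $r'$. For each piece, list the indices that are not large and have $p_i$ in that piece, by decreasing value of $s_i/r_i$. Cut the list into consecutive groups $G$ with
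\[
r'^d\le\sum_{i\in G}r_i^d\le2r'^d,
\]
except that the last group may fail the lower bound.

Put $X_G=\bigcup_{i\in G}X_i$ and $\sigma_G^d=\sum_{i\in G}s_i^d$. Apply Proposition \ref{p:spread} to the points $p_i$, $i\in G$, with radii $(\Lambda+1)r_i$. The resulting points lie in a ball of radius $O(\Lambda r')$ and satisfy the hypothesis of Lemma \ref{l:slide}. So $s(X_G,r)\le\sigma_G$ if $c$ is small enough.

Now apply Lemma \ref{l:cut} to the sets $X_G$ and the large $X_i$, noting that $\diam X\le4\Lambda r$. Only boundedly many groups come first in their lists. Minkowski's inequality therefore gives
\begin{equation}\label{e:groups}
s(X,r)\le Cr+\Big(\sum_{G\text{ first}}\sigma_G^d+\sum_{G\text{ not first}}(\sigma_G+Cr)^d+\sum_{i\text{ large}}(s_i+Cr)^d\Big)^{1/d}.
\end{equation}
Suppose $G$ directly follows the group $G^-$, and let $\lambda=\min_{G^-}s_i/r_i$. By the ordering, $\sigma_G^d\le2\lambda^dr'^d$. Hence
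\[
(\sigma_G+Cr)^d-\sigma_G^d\lesssim r\sigma_G^{d-1}+r^d\lesssim(\lambda^{d-1}+1)r'^d\le\sum_{i\in G^-}\big(r_is_i^{d-1}+r_i^d\big).
\]
Each group occurs as $G^-$ at most once, and $r\lesssim r_i$ for large $i$. So the expression in parentheses in \eqref{e:groups} is at most
\[
\sum_i\big(s_i^d+Cr_is_i^{d-1}+Cr_i^d\big)\le\sum_i(s_i+C'r_i)^d . \qedhere
\]
\end{proof}

\end{document}
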